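\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{openquestion*}{Open Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\mc}{\mathcal}
\newcommand{\p}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathsf G}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} #2\\}

\title{On the Critical Order for Completeness\\ of Groups of Diffeomorphisms}
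\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be $\R^d$ or any closed Riemannian manifold of dimension $d$, and let $s\ge0$. We prove that the group $\Diff(M)$ of smooth diffeomorphisms, with the right-invariant metric induced by $(1+\Delta)^s$, is geodesically complete if and only if $s\ge d/2+1$. Below this order we construct, without using any symmetry of $M$, smooth geodesics that break down in a self-similar way. Above it we show that geodesics with smooth endpoints are smooth, so that minimizing geodesics exist in $\Diff(M)$ itself.
\end{abstract}

\section{Introduction}

Since \cite{Arn66} many equations of hydrodynamics have been read as geodesic equations on diffeomorphism groups, and since \cite{EM70} this has been a way of solving them for short times. On the full diffeomorphism group one obtains the EPDiff equations. They include the Burgers and Camassa--Holm equations and they govern optimal deformations in image matching. Their solutions exist for all time precisely when the underlying metric is geodesically complete.

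\subsection*{Right-invariant Sobolev metrics}
Let $(M,g)$ be Euclidean $\R^d$ or a closed Riemannian manifold of dimension $d\geq1$. On $\R^d$ we call vector fields smooth if they lie in $H^\infty$, and diffeomorphisms smooth if they lie in $\Id+H^\infty$. We write $\Diff(M)$ for the group of smooth diffeomorphisms and $\Diff(M)_0$ for its identity component.

An \emph{inertia operator of order $2s$} is a symmetric elliptic operator $A\in OPS^{2s}_{1,0}$ on vector fields, with symbol bounds uniform in $x$, such that $\int_Mg(Au,u)\ge C^{-1}\|u\|_{H^s}^2$. It defines the metric
\[
G^s_\ph(X,X)=\int_M g(Au,u)\,d\mathrm{vol}\,,\qquad u=X\circ\ph^{-1}\,.
\]
We call $A$ \emph{standard} if $A-(1+\Delta)^s\in OPS^{2s-1}_{1,0}$, where $\Delta\ge0$ is the Laplacian on vector fields.

\subsection*{Strong Sobolev metrics}
For $s>d/2+1$ the diffeomorphisms of class $H^s$ form a Hilbert manifold $\mc D^s(M)$. Bruveris and Vialard \cite{BV17} proved that, if $G^s$ is smooth on $\mc D^s(M)$, then $\mc D^s(M)_0$ is geodesically and metrically complete and any two of its points are joined by a minimizing geodesic. Smoothness was established for fractional orders, in particular for $A=(1+\Delta)^s$, in \cite{BEK15,BBCEK20}. The theorem was extended to half-Lie groups in \cite{BHM25}.

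The minimizing geodesics found in this way are only of class $H^s$. A geodesic with smooth endpoints is known to be smooth if the endpoints are not conjugate \cite{Bru17}. On the torus this is also known for integer $s$, if the geodesic is assumed to have more than $d/2+2s+5$ derivatives \cite{Hes21}.

\subsection*{The critical order}
Bauer, Preston and Valletta \cite[Conj.~1]{BPV25} conjecture that on $\R^d$ the geodesic equation of an inertia operator of order $2s$ is globally well-posed if and only if $s\ge d/2+1$. Global existence at the critical order has been proved for $d=1$ \cite{PW18,BKP20}. For $(1+\Delta)^s$ on $\R^d$, breakdown is known for $s=0$ \cite{CL12}, for $s=1$ \cite{LYZ13}, and for $s=2$, $d\ge3$ \cite{BPV24}. For the homogeneous operator $\Delta^s$ on $\R^d$ it was shown for integers $s<d/2+1$ in \cite{BPV25}, and very recently for all real $s\in[1,d/2+1)$ in \cite{BHPV26}. The higher-dimensional proofs use symmetric solutions, which a general manifold does not have.

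\subsection*{Completeness}
We prove the following theorem.

\begin{theorem*}
Let $M$ be $\R^d$ or a closed Riemannian manifold and let $A$ be an inertia operator of order $2s>0$.
\begin{enumerate}
\item If $s\ge d/2+1$, then $(\Diff(M),G^s)$ is geodesically complete.
\item If $s<d/2+1$ and $A$ is standard, then $(\Diff(M),G^s)$ is not geodesically complete.
\item Let $s>d/2+1$, let $G^s$ be smooth on $\mc D^s(M)$ and, if $M=\R^d$, let $A$ be translation invariant. Then any two elements of $\Diff(M)_0$ are joined by a minimizing geodesic that lies in $\Diff(M)$.
\end{enumerate}
For $A=(1+\Delta)^s$ with $s\ge0$, geodesic completeness holds if and only if $s\ge d/2+1$.
\end{theorem*}

This proves one direction of the conjecture in full and the other for all standard operators, on closed manifolds as well as on $\R^d$. We do not obtain breakdown for arbitrary principal symbols, nor minimizing geodesics at $s=d/2+1$.

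Part~1 is a short argument with the inequality of Brezis and Gallou\"et \cite{BG80}. Most of the paper concerns part~2. We first find an exactly self-similar solution for the operator $\Delta^s$ on $\R^d$, using a fixed point problem for monotone functions. A method of this kind was used in \cite{HQWW23} for the generalized Constantin--Lax--Majda equation; for $d=s=1$ see also \cite{KKY24}. We then show that this solution has only finitely many unstable directions, and we use Brouwer's theorem to find a geodesic on $M$ that converges to it at small scales. This scheme is familiar from the construction of implosions in compressible fluids \cite{MRRS22,CGSS23}. Part~3 combines the equivariance argument of \cite{Bru17} with a Fredholm property, in the spirit of \cite{MP10}, which we prove at regularity $H^s$.

\section{Geodesics on the group $\Diff(M)$}\label{sec:geo}

Smooth time-dependent vector fields have flows in $\Diff(M)$. We can therefore describe a geodesic by its velocity $u=\p_t\ph\circ\ph^{-1}$ and its momentum, the one-form density $m=(Au)^\flat\otimes\mathrm{vol}$. Write $u=Bm$. The geodesic equation is
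\begin{equation}\label{eq:epdiff}
\p_tm+\mc L_um=0\,,\qquad \mc L_um=u\cdot\nabla m+(\nabla u)^Tm+(\dv u)m\,,
\end{equation}
where the formula for the Lie derivative holds in any chart and $((\nabla u)^Tm)_i=m_j\p_iu^j$. Thus $m$ is transported by the flow, and the energy $E=\int m\cdot u\approx\|u\|_{H^s}^2$ is conserved. Throughout, $B_r$ is the ball of radius $r$ around $0$, and $\chi\in C_c^\infty(B_1)$ is a radial function equal to $1$ on $B_{1/2}$.

For small $s$ we need a cancellation. If $A$ is standard, then modulo $S^{-2s-1}_{1,0}$ the symbol of $B$ has the form $b_0\G$, with $b_0$ a real scalar and $\G=g^{-1}$. The operator $f\mapsto \G[(\nabla Bf)^Tm+(\dv Bf)m]$ of order $1-2s$ then has the leading symbol
\begin{equation}\label{eq:skew}
i\,b_0\,\G\,(\xi m^T+m\xi^T)\,\G\,,
\end{equation}
which is skew-Hermitian. Its symmetric part therefore maps $H^{-2s}$ to $L^2$, with a bound that involves only finitely many derivatives of $m$.

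\begin{lemma}\label{lem:local}
Let $s>0$, and let $A$ be standard if $s<1/2$. Every smooth initial momentum has a unique maximal smooth solution of \eqref{eq:epdiff}. There is an $N_0$ such that the solution can be continued as long as $\|m\|_{H^{N_0}}$ is bounded. The existence time is lower semicontinuous and the solution depends continuously on the data.
\end{lemma}

\begin{proof}
For large $N_0$, all $N\ge N_0$ and any two solutions $m,m'$ we have
\begin{align*}
\tfrac d{dt}\|m\|_{H^N}&\le C_N\|m\|_{H^{N_0}}\|m\|_{H^N}\,,\\
\tfrac d{dt}\|m-m'\|_{L^2}&\le C\big(\|m\|_{H^{N_0}}+\|m'\|_{H^{N_0}}\big)\|m-m'\|_{L^2}\,.
\end{align*}
Indeed, the transport term is integrated by parts. Terms with at most $N$ derivatives on each factor are bounded by the Gagliardo--Nirenberg inequality. The remaining term has $N+1$ derivatives on $u$. It is harmless if $s\ge1/2$, and otherwise it is controlled by \eqref{eq:skew} with $f=\nabla^Nm$. The second estimate follows in the same way with $f=m-m'$.

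Both estimates hold uniformly if $B$ is replaced by the smoothing operator $B\chi(\ep\Delta)$, for which the equation is solved by iteration. The lemma now follows by passing to the limit and interpolating, as for symmetric hyperbolic systems \cite[Ch.~16]{Tay11}.
\end{proof}

\begin{theorem}\label{thm:global}
Let $s\ge d/2+1$. Then all smooth solutions of \eqref{eq:epdiff} are global.
\end{theorem}

\begin{proof}
For every integer $N\ge0$, Leibniz' rule and one integration by parts give
\begin{equation}\label{eq:simple}
\tfrac d{dt}\|m\|_{H^N}\le C_N\|u\|_{C^{N+1}}\|m\|_{H^N}\,.
\end{equation}
Localize $u$ to charts, split its Fourier integral at $|\xi|=R\ge e$ and apply the Cauchy--Schwarz inequality. Since $s\ge d/2+1$ and $2s>d/2+2$, we obtain
\[
\|u\|_{C^1}\le C\sqrt{\log R}\,\|u\|_{H^s}+CR^{-1}\|u\|_{H^{2s}}\,.
\]
Take $R=e+\|m\|_{L^2}$. By \eqref{eq:simple} with $N=0$, the function $z=\log R$ satisfies $\dot z\le C(1+\sqrt{Ez})$, so it is bounded on bounded time intervals. For $N\ge1$ we have $\|u\|_{C^{N+1}}\le C\|m\|_{H^{N-1}}$, again because $2s>d/2+2$. Hence \eqref{eq:simple} bounds all higher norms by induction. Negative times are covered by the symmetry $u(t)\mapsto-u(-t)$.
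\end{proof}

In two situations breakdown is elementary.

\begin{remark}\label{rem:zero}
Let $s=0$ and $A=\Id$. The argument of \cite{CL12} works on any manifold. A zero $x_*$ of $u$ stays a zero, and $W=\nabla u(t,x_*)$ satisfies $\dot W+W^2+W^TW+(\operatorname{tr}W)W=0$. If $W(0)=-\Id$, then $W=-\Id/(1-(d+2)t)$, which blows up.
\end{remark}

\begin{remark}
On $\R^d$ there is a virial argument, similar to Glassey's for the Schr\"odinger equation \cite{Gla77}. Let $A=(\varsigma+\Delta)^s$ with $\varsigma\in\{0,1\}$ and $0\le s<d/2+1$. Let $m\neq0$ be a smooth, compactly supported, $O(d)$-equivariant solution with $x\cdot m\le0$ at $t=0$. The flow preserves rays, so this sign persists. With $b=(\varsigma+|\xi|^2)^{-s}$, Plancherel's theorem gives
\[
\frac d{dt}\int x\cdot m=\int m\cdot(u-x\cdot\nabla u)=E+\frac12\int(d\,b+\xi\cdot\nabla b)|\hat m|^2\ge\Big(\frac d2+1-s\Big)E\,.
\]
The integrals converge because $\hat m(0)=0$. Since $\int x\cdot m\le0$, the solution exists only for a finite time. This includes $\Delta^s$ with $0<s<1$, which is left open in \cite{BHPV26}. The remark will not be used below.
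\end{remark}

\section{Existence of a self-similar solution}\label{sec:profile}

In Sects.~\ref{sec:profile}--\ref{sec:blowup} we set $n=d+2$ and assume that $0<2s<n$ and that $A$ is standard. Let $I=|D|^{-2s}$ be the Riesz potential on $\R^n$; its kernel is a positive multiple of $|y|^{2s-n}$. We identify radial functions with functions of $r=|y|$ and write $\jy=(1+|y|^2)^{1/2}$.

\begin{theorem}\label{thm:profile}
There exist $c>1$ with $\nu:=n-2sc>0$, and smooth, positive, radially non-increasing functions $\Omega$ and $\omega=I\Omega$ on $\R^n$, such that $\omega(0)=1$ and
\begin{equation}\label{eq:profile}
(c-\omega)\,r\Omega'=(n\omega+2r\omega'-n)\,\Omega\,.
\end{equation}
For all $\theta<n/c$ and $j\ge0$ we have $|\nabla^j\Omega|\le C\jy^{-\theta-j}$ and $|\nabla^j\omega|\le C\jy^{2s-\theta-j}$.
\end{theorem}

\begin{proof}
\step1{A fixed point problem.}
Let $K(r)=I1_{B_1}(0)-I1_{B_1}(r)$. This function is continuous and bounded. It is non-decreasing, since convolution preserves radial monotonicity. It is smooth near $0$, and the divergence theorem gives $K''(0)>0$. Hence $K(r)\approx\min(r^2,1)$. For a continuous function $\Omega$ on $(0,\infty)$ that is non-increasing and tends to $0$, put
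\[
J\Omega(r)=\int_0^\infty\rho^{2s}K(r/\rho)\,(-d\Omega(\rho))\,.
\]
Writing $\Omega$ as a superposition of indicator functions of balls, we see that $J\Omega(\infty)=I\Omega(0)\in[0,\infty]$. If this number is finite, then $J\Omega=I\Omega(0)-I\Omega$.

Choose $\beta$ with $\max(0,2s-2)<\beta<2s$ and let $f_1=\beta/(n-\beta)$. Let $\mc C$ be the set of continuous non-decreasing functions $f\ge0$ on $(0,\infty)$ with $f(1)=f_1$. It is closed and convex in the topology of locally uniform convergence. For $f\in\mc C$ define
\[
\Omega_f(r)=\Big(\frac{1+f_1}{1+f(r)}\Big)^2\exp\Big(-n\int_1^r\frac{f}{1+f}\,\frac{d\rho}\rho\Big)\,,\qquad
\Phi(f)=f_1\frac{J\Omega_f}{J\Omega_f(1)}\,.
\]
The function $nf/(1+f)$ is at most $\beta$ on $(0,1]$ and at least $\beta$ on $[1,\infty)$. So $\Omega_f$ is non-increasing, $\Omega_f(r)\le(1+f_1)^2r^{-\beta}$ for all $r>0$, and $\Omega_f(1)-\Omega_f(2)\ge1-2^{-\beta}$. The last inequality bounds $J\Omega_f(1)$ from below, uniformly in $f$.

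The interval $[R,2R]$ contributes at most $CR^{2s-\beta}\min(r^2/R^2,1)$ to $J\Omega_f(r)$. Since $0<2s-\beta<2$, the sum over dyadic $R$ converges, uniformly in $f$ and locally uniformly in $r$, and $J\Omega_f(r)\le Cr^{2s-\beta}$. It follows that $\Phi(\mc C)\subset\mc C$ is locally bounded and equicontinuous. It also follows that $\Phi$ is continuous, because $f_i\to f$ implies vague convergence of $d\Omega_{f_i}$. By the Schauder--Tychonoff theorem $\Phi$ has a fixed point $f$.

\step2{The exponent $c$.}
As $f\le Cr^{2s-\beta}$, the function $\Omega_f$ extends continuously to $0$. Let $\theta_\infty=\lim_{r\to\infty}nf/(1+f)$. If $\theta_\infty\le2s$, then $f$ is bounded and $\Omega_f\ge C^{-1}r^{-2s}$ for $r\ge1$. This gives $J\Omega_f(\infty)=I\Omega_f(0)=\infty$, so $f=\Phi(f)$ is unbounded, a contradiction. Hence $\theta_\infty>2s$.

We have $\Omega_f\le C\jy^{-\theta}$ for every $\theta<\theta_\infty$. Thus $I\Omega_f(0)<\infty$, and $f$ has a finite limit $f_\infty$. Set $\Omega=\Omega_f/I\Omega_f(0)$, $\omega=I\Omega$ and $c=1+1/f_\infty$. Then $f=f_\infty(1-\omega)$ and $n/c=\theta_\infty>2s$. Moreover
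\begin{equation}\label{eq:Omega}
\Omega(y)=\frac{C}{(c-\omega(y))^2}\exp\Big(-n\int_0^1\frac{1-\omega(ty)}{c-\omega(ty)}\,\frac{dt}t\Big)\,.
\end{equation}

\step3{Regularity.}
Since $\Omega$ is bounded, $\omega$ is H\"older continuous. If $\omega\in C^\alpha_{\rm loc}$, then $\Omega\in C^\alpha_{\rm loc}$ by \eqref{eq:Omega}, and then $\omega\in C^{\alpha'}_{\rm loc}$ for all $\alpha'<\alpha+2s$. So both functions are smooth, and \eqref{eq:profile} is the logarithmic derivative of \eqref{eq:Omega}.

Now let $2s<\theta<n/c$. For $R\ge1$ the functions $\Omega_R=R^\theta\Omega(R\,\cdot)$ are bounded by $C|y|^{-\theta}$, and $I\Omega_R=R^{\theta-2s}\omega(R\,\cdot)$. By \eqref{eq:Omega}, the quotient $\Omega(Rr)/\Omega(R)$ is determined by the values of $\omega(R\,\cdot)$ between $1$ and $r$. The same bootstrap therefore bounds all derivatives of $\Omega_R$ and $I\Omega_R$ on fixed annuli, uniformly in $R$.
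\end{proof}

On $\R^d$ we define
\[
\bar m=-y\,\Omega(|y|)\,,\qquad\bar u=-y\,\omega(|y|)\,,\qquad\mc S=c\,y\cdot\nabla+n-c\,.
\]
In this notation \eqref{eq:profile} reads
\begin{equation}\label{eq:steady}
\mc S\bar m+\mc L_{\bar u}\bar m=0\,.
\end{equation}
We also note that $\nabla\bar u$ is symmetric, that $-\nabla\bar u\le\omega\Id\le\Id$, and that $\nabla\bar u(0)=-\Id$.

\section{Weighted Sobolev spaces}

Let $\sum_R\psi_R=1$, $R\in\{1,2,4,\dots\}$, be a radial dyadic partition of unity on $\R^d$, with $\psi_R$ supported where $\jy\approx R$. Let $\tilde\psi_R$ be similar cut-offs that equal $1$ near $\supp\psi_R$. The space $H^k_p$ is defined by the norm
\[
\|f\|_{k,p}^2=\sum_RR^{-2p}\|(\psi_Rf)(R\,\cdot)\|_{H^k}^2\,.
\]
For integer $k\geq0$ this is equivalent to $\sum_{j\le k}\|\jy^{j-p-d/2}\nabla^jf\|_{L^2}^2$. Test functions are dense. The following facts are inherited from $H^k$:
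\begin{itemize}
\item $|\nabla^jf|\le C\jy^{p-j}\|f\|_{k,p}$ if $k>j+d/2$;
\item $H^k_p\cdot H^k_{p'}\subset H^k_{p+p'}$ if $k>d/2$;
\item the usual interpolation inequalities in $k$ hold;
\item $H^k_p$ embeds compactly in $H^{k'}_{p'}$ if $k>k'$ and $p<p'$.
\end{itemize}

\subsection{Boundedness of pseudodifferential operators}
For $\ell\in[0,1]$ let $\Sigma^\theta_\ell$ be the class of symbols $a(y,\xi)$ that vanish for $\ell|y|\ge5$ and satisfy
\[
|\p_y^\beta\p_\xi^\alpha a|\le C_{\alpha\beta}\jy^{-|\beta|}(\ell+|\xi|)^{-\theta-|\alpha|}\,.
\]
For $\ell=0$ there is no support condition, and a singularity at $\xi=0$ is allowed. All bounds below depend on $a$ only through the $C_{\alpha\beta}$, and not on $\ell$.

\begin{lemma}\label{lem:op}
Let $a\in\Sigma^\theta_\ell$, $p+\theta<0$, $k\ge0$ and $f\in H^k_p$. Assume either $p>-d$, or $-d-1<p<-d$ and $\int f=0$. Then
\[
\|a(y,D)f\|_{k+\theta,p+\theta}\le C\|f\|_{k,p}\,.
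\]
More precisely, set $f_R=(\tilde\psi_Rf)(R\,\cdot)$ and $a_R=R^{-\theta}\psi_R(Ry)a(Ry,\xi/R)(1-\chi(\xi))$. Then the $a_R$ are bounded in $S^{-\theta}_{1,0}$ and, for every $N$,
\begin{equation}\label{eq:localform}
(\psi_R\,a(y,D)f)(R\,\cdot)=R^\theta\big(a_R(y,D)f_R+e_R\big)\,,\qquad\sum_RR^{-2p}\|e_R\|_{H^N}^2\le C_N\|f\|_{0,p}^2\,.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the second statement. Only $R$ with $R\ell\le C$ contribute, and this gives the bound on $a_R$.

We have $\int|\psi_Qf|\le CQ^{d+p}\gamma_Q$ with $\|\gamma\|_{\ell^2}\le\|f\|_{0,p}$. For $\Phi$ in a bounded set of Schwartz functions and dyadic $R'$, this implies
\begin{equation}\label{eq:moment}
\Big|R'^{-d}\int\Phi(z/R')f(z)\,dz\Big|\le R'^{\,p}c_{R'}\,,\qquad\|c_{R'}\|_{\ell^2}\le C\|f\|_{0,p}\,.
\end{equation}
Indeed, if $p>-d$, the shell $Q$ contributes at most $CR'^{\,p}\gamma_Q(Q/R')^{d+p}\min(1,R'/Q)^J$ for any $J$. In the other case we subtract $\Phi(0)$ and obtain $CR'^{\,p}\gamma_Q(Q/R')^{d+p}\min(1,Q/R')$. Either way Young's inequality gives \eqref{eq:moment}.

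The remainder $e_R$ has two parts. The first is $a_R(y,D)$ applied to $((1-\tilde\psi_R)f)(R\,\cdot)$. The second comes from the frequencies $\chi(R\xi)$. We split these into dyadic blocks $|\xi|\approx1/R'$ with $R'\ge R$; if $\ell>0$, all frequencies $|\xi|\lesssim\ell$ form one last block with $R'\approx1/\ell$. Each block has the form
\[
(R'/R)^\theta R'^{-d}\int\Phi(y,z/R')f(z)\,dz\,,
\]
and so does the first part, with $R'=R$. Here $\Phi$ is smooth and compactly supported in $y$ and Schwartz in the second variable, with uniform bounds. By \eqref{eq:moment},
\[
R^{-p}\|e_R\|_{H^N}\le C\sum_{R'\ge R}(R'/R)^{p+\theta}c_{R'}\,.
\]
Since $p+\theta<0$, Young's inequality concludes the proof.
\end{proof}

\subsection{The space of momenta}
Fix $\sigma\in(0,1)$ such that $3\sigma<\nu/c$ and $3\sigma<d/2+1-s$. If $2s<d+1$ we also require $3\sigma<d+1-2s$. From now on
\[
p=1-2s-\sigma\,,\qquad\kappa=\sigma/2\,,\qquad\|\cdot\|_k=\|\cdot\|_{k,p}\,.
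\]
We distinguish two cases.
\begin{itemize}
\item[(I)] If $2s<d+1$, then $p>-d$. We set $X^k=H^k_p$ and $Pf=0$.
\item[(II)] If $2s\ge d+1$, then $-d-1<p<p+\kappa<-d$. We set $Pf=\int f$ and $X^k=\{f\in H^k_p:Pf=0\}$.
\end{itemize}
Fix a test function $\phi$ with integral $1$. In both cases $\Pi f=f-(Pf)\phi$ is a bounded projection of $H^k_p$ onto $X^k$.

By Thm.~\ref{thm:profile} we have $|\nabla^j\bar m|\le C\jy^{p-2\sigma-j}$ and $|\nabla^{j+1}\bar u|\le C\jy^{-3\sigma-j}$. As $\bar m$ is odd, it lies in every $X^k$.

Let $q(\xi)=i\xi|\xi|^{-2s}\in\Sigma_0^{2s-1}$. For $h\in X^k$ let $\mc Ih$ be the vector field that vanishes at $0$ and has gradient $q(D)h$. Lem.~\ref{lem:op} with the weight $p+\kappa$ gives
\begin{equation}\label{eq:I}
\|\nabla\mc Ih\|_{k+2s-1,-\kappa}\le C\|h\|_{k,p+\kappa}\le C\|h\|_k\,.
\end{equation}
By Bochner's relation \cite[Ch.~IV]{SW71}, a radial Fourier multiplier acts on $y\,\Omega(|y|)$ in $\R^d$ as it acts on $\Omega$ in $\R^{d+2}$. Applying this to cut-offs of $\Omega$ and passing to the limit, we find $\mc I\bar m=\bar u$.

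Finally, if $v(0)=0$ and $k>d/2$, integration along rays gives $|v|\le C\jy^{1-\kappa}\|\nabla v\|_{k,-\kappa}$. Therefore
\begin{equation}\label{eq:Lie}
\|v\|_{k+1,1}\le C\|\nabla v\|_{k,-\kappa}\,,\qquad\|\mc L_vf\|_k\le C\|\nabla v\|_{k,-\kappa}\|f\|_{k+1}\,.
\end{equation}

\section{Estimates in self-similar variables}

\subsection{The rescaled equation}
Fix $x_*\in M$ and a chart with image $\R^d$ in which $x_*=0$ and $g(0)=\Id$. Multiplying $B$ on both sides by a cut-off, we obtain a symbol $b\in S^{-2s}_{1,0}$ that vanishes for $|x|\ge4$, such that $Bm=b(x,D)m$ on $B_3$ whenever $\supp m\subset B_3$. Modulo $S^{-2s-1}_{1,0}$ it is a real scalar multiple of $g^{-1}(x)$, and $b(0,\xi)-|\xi|^{-2s}$ has order $-2s-1$ for $|\xi|\ge1$. We modify $g$ outside $B_4$ so that it is Euclidean near infinity.

Let $m$ be a solution supported in $\overline{B_2}$ and let $\zeta$ be a particle trajectory with $|\zeta|\le1$. For $T>0$ and $\tau\geq0$ we introduce
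\begin{gather*}
t=T-\nu^{-1}e^{-\nu\tau}\,,\qquad\ell=e^{-c\tau}\,,\qquad y=(x-\zeta)/\ell\,,\\
m(t,x)=e^{\nu\tau}\ell^{1-2s}\mu(\tau,y)\,,\qquad u(t,x)-u(t,\zeta)=e^{\nu\tau}\ell\,V(\tau,y)\,,
\end{gather*}
where $u$ is extended from $B_3$ as $b(x,D)m$. Since $\nu+c(2s-1)=n-c$, equation \eqref{eq:epdiff} becomes
\begin{equation}\label{eq:rescaled}
\p_\tau\mu+\mc S\mu+\mc L_V\mu=0\,,\qquad V(0)=0\,,\qquad\nabla V=q_\tau(y,D)\mu\,.
\end{equation}
Here $q_\tau=i\xi b_\tau+\nabla_yb_\tau$ and $b_\tau(y,\xi)=\ell^{-2s}b(\zeta+\ell y,\xi/\ell)$. We have $q_\tau\in\Sigma_\ell^{2s-1}$ uniformly. We write
\[
\mu=\bar m+h+(P\mu)\phi\,,\qquad h=\Pi\mu-\bar m\in X^k\,.
\]

\begin{lemma}\label{lem:velocity}
Assume in addition that $\sqrt E\le C_0e^{\nu\tau}\ell^{2\sigma}$. Then $|P\mu|\le C\ell^\sigma$, and $V=\bar u+\mc Ih+w$ with
\begin{equation}\label{eq:w}
\|\nabla w\|_{j+2s-1,-\kappa}\le C_j(\ell^\kappa+|\zeta|)(1+\|\mu\|_j)\qquad\text{for all }j\ge0\,.
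\end{equation}
If $k>d/2+1$, then $e^{-\nu\tau}|u|\le C\ell^\kappa(1+\|\mu\|_k)$ on $B_3$.
\end{lemma}

\begin{proof}
We have $\nabla w=(q_\tau-q)(y,D)\Pi\mu+q_\tau(y,D)(P\mu)\phi$. The symbol $q_\tau-q$ is a sum of three terms.
\begin{itemize}
\item The first comes from $b(x,\xi)-b(0,\xi)$. Since $\min(1,|x|)\le|\zeta|+(\ell\jy)^\kappa$, it lies in $(\ell^\kappa+|\zeta|)\jy^\kappa\,\Sigma_0^{2s-1}$.
\item The second comes from $b(0,\xi)-|\xi|^{-2s}$, which is $O(|\xi|^{-2s-\kappa})$ for all $\xi\ne0$, with corresponding bounds for derivatives. It lies in $\ell^\kappa\Sigma_0^{2s-1+\kappa}$.
\item The third is $\nabla_yb_\tau$. It lies in $\ell^\kappa\Sigma_\ell^{2s-1+\kappa}$.
\end{itemize}
Lem.~\ref{lem:op} bounds all three contributions by the right side of \eqref{eq:w}.

In case (II), pairing $m$ with a fixed smooth vector field shows $|\int m|\le C\sqrt E$. Since $\int m=e^{\nu\tau}\ell^{d+1-2s}P\mu$, this gives $|P\mu|\le C\ell^{\sigma-p-d}\le C\ell^\sigma$. Moreover $q_\tau\in\ell^{p+d}\Sigma_\ell^{d-\sigma}$. Applying Lem.~\ref{lem:op} to $\phi$ with the weight $-d+\kappa$, we get $\|q_\tau(y,D)(P\mu)\phi\|_{N,-\kappa}\le C_N\ell^\sigma$ for all $N$. This proves \eqref{eq:w}.

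By \eqref{eq:I} and \eqref{eq:w} we have $|V|\le C\jy^{1-\kappa}(1+\|\mu\|_k)$. So the oscillation of $e^{-\nu\tau}u$ on $B_3$ is at most $C\ell^\kappa(1+\|\mu\|_k)$. Its $L^2$-norm on $B_3$ is at most $C\ell^{2\sigma}$, and the last claim follows.
\end{proof}

\subsection{Damping of high derivatives}
The linearization of \eqref{eq:steady} is the operator
\[
Lh=-\mc Sh-\mc L_{\bar u}h-\mc L_{\mc Ih}\bar m\,.
\]
For $s<1/2$ let $L^\ep$ be defined in the same way, with $q(\xi)\chi(\ep\xi)$ in place of $q(\xi)$ in the last term. Put $\eta=(\nu-c\sigma)/8>0$ and $j_*=j-p-d/2$. For a uniformly positive matrix $\G$ acting on the values of $f$, the quantity
\[
\mc E_N(f)=\sum_{j=0}^N\int\varrho_j^2\;\nabla^jf\cdot\G\nabla^jf\,dy\,,\qquad\varrho_j=(R_0^2+|y|^2)^{j_*/2}\,,
\]
is equivalent to $\|f\|_N^2$.

\begin{proposition}\label{prop:energy}
There is an integer $k\ge N_0$ such that the following holds for $N\ge k$ and sufficiently large $R_0=R_0(N)$.
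\begin{enumerate}
\item Let $\G=\Id$. There is a ball $\mc B$ such that solutions $h\in C^1(X^N)\cap C(X^{N+1})$ of $\p_\tau h=Lh$ satisfy
\[
\tfrac d{d\tau}\mc E_N(h)\le-2\eta\,\mc E_N(h)+C\|h\|_{L^2(\mc B)}^2\,.
\]
The same holds for $L^\ep$, uniformly in $\ep$.
\item Let $N=k+4$ and $\G=g^{-1}(\zeta+\ell y)$. If the assumptions of Lem.~\ref{lem:velocity} hold and $\|h\|_k+\ell+|\zeta|$ is small enough, then
\[
\tfrac d{d\tau}\mc E_N(\mu)\le-2\eta\,\mc E_N(\mu)+C\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f=h$ in part~1 and $f=\mu$ in part~2. Then
\[
\p_\tau f+\mc Sf+\mc L_Vf+\mc L_v\bar m=0\,,
\]
where $(V,v)=(\bar u,\mc Ih)$ in part~1 and $v=0$ in part~2. Let $\delta=2s$ if $s\le1/2$, and $\delta=\min(1,2s-1)$ otherwise. Set $\mc R=\|h\|_{N-\delta,p+\kappa}$ in part~1 and $\mc R=1+\|\mu\|_{N-\delta}$ in part~2. We will show that
\begin{equation}\label{eq:goal}
\tfrac12\tfrac d{d\tau}\mc E_N(f)\le-3\eta\,\mc E_N(f)+C\|f\|_N\mc R\,.
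\end{equation}
This suffices. In part~1 the compact embedding gives $\mc R\le\ep'\|h\|_N+C\|h\|_{L^2(\mc B)}$ for any $\ep'>0$ and a suitable ball $\mc B$. In part~2 interpolation with the bound on $\|\mu\|_k$ gives $\mc R\le\ep'\|\mu\|_N+C$.

To prove \eqref{eq:goal} we differentiate the equation $j\le N$ times and pair it with $\varrho_j^2\G\nabla^jf$.

\step1{Terms with at least $j$ derivatives on $f$.}
Suppose first that $V=\bar u$, and ignore derivatives of $\G$. We integrate the transport term by parts and use $-\nabla\bar u\le\omega\Id$. The contribution of these terms is then at most $\int\Gamma_j\varrho_j^2\nabla^jf\cdot\G\nabla^jf$, where
\begin{align*}
\Gamma_j&=j_*\frac{(c-\omega)|y|^2}{R_0^2+|y|^2}+\frac{cd}2-jc-(n-c)+j\omega+C_1|\nabla\bar u|\\
&=-8\eta-j_*\frac{cR_0^2+\omega|y|^2}{R_0^2+|y|^2}+j\omega+C_1|\nabla\bar u|\,,
\end{align*}
and $C_1$ does not depend on $j$ or $R_0$.

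Since $c>1$, we can choose $k$ such that $cN_*>N+C_1\|\nabla\bar u\|_\infty$ for all $N\ge k$. Outside some ball we have $N\omega+C_1|\nabla\bar u|\le4\eta$. Inside this ball $\Gamma_N\le-8\eta$ once $R_0$ is large. Thus $\Gamma_N\le-4\eta$ everywhere. For $j<N$ we have $\Gamma_j\le-8\eta+C\jy^{-\sigma}$, and the second summand contributes at most $C\|f\|_N\mc R$.

In part~2, replacing $\bar u$ by $V$ changes $\Gamma_j$ by $O(\|\nabla(V-\bar u)\|_\infty)$. The derivatives of $\G$ enter through
\[
\big(\p_\tau+(cy+V)\cdot\nabla\big)\G=e^{-\nu\tau}u\cdot\nabla_xg^{-1}\,.
\]
By \eqref{eq:I} and Lem.~\ref{lem:velocity}, both errors together are smaller than $\eta$ on $\supp\mu$.

\step2{Other terms with at most $N$ derivatives on the velocity.}
In part~1, the terms $\nabla^{i+1}\bar u\,\nabla^{j-i}h$ with $i\ge1$ have weighted $L^2$-norm at most $C\|h\|_{N-1,p+\kappa}$. The terms from $\mc L_v\bar m$ have norm at most $C\|v\|_{N,1}\le C\mc R$, by \eqref{eq:I} and \eqref{eq:Lie}.

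In part~2 the terms are $\nabla^i(\nabla V)\,\nabla^{j-i}\mu$ with $1\le i\le N-1$. One factor carries at most $N/2$ of the $j$ derivatives. For large $k$ it is bounded pointwise, with the appropriate weight, by $C(1+\|\mu\|_k)\le C$. The other factor is bounded in weighted $L^2$ by $C\mc R$, because $\|\nabla V\|_{N-1,-\kappa}\le C(1+\|\mu\|_{N-2s})$.

\step3{The term with $N+1$ derivatives on the velocity.}
Let $(U,m')=(v,\bar m)$ in part~1 and $(U,m')=(V,\mu)$ in part~2. It remains to bound, for $|\alpha|=N$,
\begin{equation}\label{eq:top}
\int\varrho_N^2\;\p^\alpha f\cdot\G\big[(\p^\alpha\nabla U)^Tm'+(\p^\alpha\dv U)m'\big]\,.
\end{equation}
If $s>1/2$, then $\|\nabla U\|_{N,-\kappa}\le C\mc R$ and we are done.

Let $s\le1/2$, so that we are in case (I). Write $\nabla U=\sum_R\psi_R\nabla U$ and apply \eqref{eq:localform} with $\theta=2s-1$ and the weight $p+\kappa$. For $|\xi|\geq1$ and modulo a bounded subset of $S^{-2s}_{1,0}$, the symbol $a_R$ is $i\xi$ times a real scalar times $\G(Ry)$. The commutator $[\p^\alpha,a_R(y,D)]$ has order $N-2s$. After rescaling, the main part of the $R$-th summand is therefore $R^{-2p-\sigma}$ times a quadratic form in $\p^\alpha f_R$, whose leading symbol has the form \eqref{eq:skew} with coefficient $R^{-p}m'(R\,\cdot)$. For large $k$ this coefficient is bounded in the required $C^J$-norm. Hence \eqref{eq:top} is bounded in absolute value by
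\[
C\sum_RR^{-2p-\sigma}\|f_R\|_{H^N}\big(\|f_R\|_{H^{N-2s}}+\|e_R\|_{H^N}\big)\le C\|f\|_N\mc R\,.
\]
All the bounds used hold uniformly for $L^\ep$ as well.
\end{proof}

We fix this $k$ from now on.

\begin{proposition}\label{prop:split}
The operator $L$ defines a strongly continuous semigroup $e^{\tau L}$ on $X^k$, whose generator extends $L|_{X^{k+1}}$. The essential spectral radius of $e^L$ is at most $e^{-\eta}$.
\end{proposition}

\begin{proof}
The operator $-\mc S-\mc L_{\bar u}$ generates a strongly continuous group on each $H^N_p$, given by transport along the vector field $(c-\omega)y$. If $s\ge1/2$, then $h\mapsto\mc L_{\mc I\Pi h}\bar m$ is a bounded perturbation by \eqref{eq:I} and \eqref{eq:Lie}.

In case (II) we must check that $X^N$ is invariant. For $h\in X^N$ we have
\[
\int Lh=-\int(\nabla\mc I\bar m)^Th-\int(\nabla\mc Ih)^T\bar m=0\,,
\]
because $q(D)$ is skew-symmetric on test functions of mean zero and both integrals are continuous on $X^N\times X^N$. So $Ph$ satisfies a homogeneous linear ODE along the semigroup, and invariance follows.

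If $s<1/2$, the same construction applies to $L^\ep$. By Prop.~\ref{prop:energy} the semigroups $e^{\tau L^\ep}$ are bounded on each $X^N$, $N\ge k$, uniformly in $\ep$ and locally uniformly in $\tau$. By Lem.~\ref{lem:op}, $L^\ep\to L$ in norm as operators $X^{N+2}\to X^N$. Duhamel's formula and density then show that they converge strongly to the desired semigroup.

By Prop.~\ref{prop:energy} and density,
\[
\mc E_k(e^Lh)\le e^{-2\eta}\mc E_k(h)+C\int_0^1\|e^{\tau L}h\|_{L^2(\mc B)}^2\,d\tau\,.
\]
The map $h\mapsto e^{\tau L}h$ is bounded from $X^k$ into $H^1([0,1]\times\mc B)$, hence compact into $L^2([0,1]\times\mc B)$. So the essential norm of $e^L$ with respect to the Hilbert norm $\mc E_k^{1/2}$ is at most $e^{-\eta}$.
\end{proof}

\section{Breakdown below the critical order}\label{sec:blowup}

\begin{theorem}\label{thm:blowup}
Let $0<s<d/2+1$, let $A$ be standard and let $x_*\in M$. There exist $T<\infty$, a smooth solution of \eqref{eq:epdiff} on $[0,T)$ and a particle trajectory $\zeta(t)$, such that
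\[
\zeta(t)\to x_*\quad\text{and}\quad\nu(T-t)\,\nabla u(t,\zeta(t))\to-\Id\qquad\text{as }t\to T\,.
\]
\end{theorem}

\begin{proof}
By Prop.~\ref{prop:split} we can choose $\gamma\in(0,\eta)$ with $3\gamma\le c\kappa$, such that $e^L$ has no spectrum on the circle of radius $e^{-\gamma}$. The spectral projection $\mathsf P$ for the exterior of this circle has finite rank; let $W$ be its range. The operator $e^\gamma e^L$ has spectral radius less than $1$ on $\ker\mathsf P$. On $W\times\R^d$, with the maximum of the two norms, let
\[
\Lambda=e^\gamma e^L|_W\oplus e^{2\gamma}\Id\,.
\]
Then $\Lambda^{-1}$ has spectral radius less than $1$. Since test functions are dense in $X^k$, there is a linear map $\iota:W\to X^k\cap C_c^\infty$ with $\mathsf P\iota=\Id$.

\step1{The initial data.}
Let $j_0$ be a large integer; no constant below depends on it. Put $T=e^{-\nu j_0}/\nu$, so that $\tau=j_0$ corresponds to $t=0$. Set $\ell_0=e^{-cj_0}$ and $h_*=(\chi(\ell_0\,\cdot)-1)\bar m$. Then $h_*\in X^N$ and $\|h_*\|_N\le C_N\ell_0^\sigma$ for all $N$. For $a=(a',a'')$ in the closed unit ball $\mathbb B$ of $W\times\R^d$ we prescribe
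\[
\zeta(j_0)=e^{-2\gamma j_0}a''\,,\qquad\mu(j_0)=\chi(\ell_0\,\cdot)\bar m+\iota\big(e^{-\gamma j_0}a'-\mathsf Ph_*\big)\,.
\]
The corresponding momentum $m(0)$ is smooth and supported in $B_{5/4}$. We have $\|h(j_0)\|_k\le Ce^{-\gamma j_0}$ and $\|\mu(j_0)\|_{k+4}\le C$.

Next we bound the energy. Let $F$ range over a bounded set of test functions, of mean zero in case (II). Let $s'=\max(0,2s-1-d/2+3\sigma)$. By the choice of $\sigma$ we have $s'\le s<d/2+1$, and $s'<d/2$ in case (I). So the norms $\|F\|_{\dot H^{-s'}}$ are bounded, and for $r\le C$
\[
\|r^{1-2s}F(\cdot/r)\|_{H^{-s}}\le r^{1-2s+s'+d/2}\|F\|_{\dot H^{-s'}}\le Cr^{3\sigma}\,.
\]
The dyadic pieces of $\chi(\ell_0\,\cdot)\bar m$ are odd. Hence $e^{-\nu j_0}m(0)$ is a sum of translates of such functions, with $r=R\ell_0$ and coefficients $R^{-2\sigma}$, over dyadic $R\le C/\ell_0$. Summing gives $\sqrt E\le C_0e^{\nu j_0}\ell_0^{2\sigma}$. As $\nu>2c\sigma$, the energy assumption of Lem.~\ref{lem:velocity} holds for all $\tau\ge j_0$.

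\step2{Control of the solution by finitely many parameters.}
For integers $j\ge j_0$ put
\[
a_j=\big(e^{\gamma j}\mathsf Ph(j),\,e^{2\gamma j}\zeta(j)\big)\,,
\]
so that $a_{j_0}=a$. Let $D_j$ be the set of $a\in\mathbb B$ for which the solution exists up to $\tau=j$, is supported in $\overline{B_2}$ until then, and satisfies $|a_i|\le1$ for $j_0\le i\le j$. We claim that for $a\in D_j$ the solution exists on $[j_0,j+1]$, is supported in $B_{3/2}$, and satisfies there
\begin{equation}\label{eq:decay}
\|h\|_k\le Ce^{-\gamma\tau}\,,\qquad|\zeta|\le Ce^{-2\gamma\tau}\,.
\end{equation}
We also claim that
\begin{equation}\label{eq:rec}
a_{j+1}=\Lambda a_j+r_j\,,\qquad|r_j|\le Ce^{-\gamma j/4}\,.
\end{equation}

Consider an interval $[j_0,\tau_1]\subset[j_0,j+1]$ on which the weaker conditions
\begin{equation}\label{eq:boot}
\supp m\subset\overline{B_2}\,,\qquad\|h\|_k\le e^{-5\gamma\tau/6}\,,\qquad|\zeta|\le e^{-3\gamma\tau/2}
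\end{equation}
hold. They hold with room to spare at $j_0$. On this interval Prop.~\ref{prop:energy} gives $\|\mu\|_{k+4}\le C$. By Lem.~\ref{lem:velocity}, particles in $B_3$ move with speed at most $Ce^{-3\gamma\tau}$ in the time $\tau$. Thus the support stays in $B_{3/2}$, and $|\zeta(\tau)-\zeta(i)|\le Ce^{-3\gamma i}$ for $j_0\le i\le\tau$.

Applying $\Pi$ to \eqref{eq:rescaled} and using \eqref{eq:steady}, we get $\p_\tau h=Lh+F$ with
\[
F=-\Pi\big[\mc L_{\mc Ih}h+\mc L_w(\bar m+h)+(\mc S+\mc L_V)(P\mu)\phi\big]\,.
\]
By interpolation, $\|h\|_{k+1}^2\le C\|h\|_k^{3/2}\|h\|_{k+4}^{1/2}$. So \eqref{eq:I}, \eqref{eq:Lie} and Lem.~\ref{lem:velocity} give
\[
\|F\|_k\le C\big(\|h\|_k^{3/2}+\ell^\kappa+|\zeta|\big)\le Ce^{-5\gamma\tau/4}\,.
\]
By Duhamel's formula, $\|h(\tau)-e^{(\tau-i)L}h(i)\|_k\le Ce^{-5\gamma i/4}$ for integers $i$ and $i\le\tau\le i+1$.

Iterating this estimate on $\ker\mathsf P$ bounds $e^{\gamma i}\|(1-\mathsf P)h(i)\|_k$ by a constant. Together with $|a_i|\le1$ this gives \eqref{eq:decay} on $[j_0,\tau_1]$. For large $j_0$ we have thus strictly improved \eqref{eq:boot}. The bound on $\|\mu\|_{k+4}$ and Lem.~\ref{lem:local} allow us to continue the solution, so we may take $\tau_1=j+1$. Finally \eqref{eq:rec} follows by applying $\mathsf P$ to Duhamel's formula and using the bound on $\zeta(j+1)-\zeta(j)$.

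\step3{Choice of the parameters.}
By Step~2 and Lem.~\ref{lem:local}, the functions $a_{j+1}$ and $r_j$ are bounded and continuous on $D_j$, and $D_{j+1}=\{a\in D_j:|a_{j+1}|\le1\}$. Let $\Theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Define $\Theta_j=\prod_{i=j_0}^j\Theta(|a_i|)$ on $D_j$, and $\Theta_j=0$ on $\mathbb B\setminus D_j$. By induction, $\Theta_j$ and $\Theta_jr_j$ are continuous on $\mathbb B$. By \eqref{eq:rec} the series
\[
\Psi_j(a)=-\sum_{i\ge j}\Lambda^{j-i-1}\Theta_i(a)r_i(a)
\]
converge uniformly, and $|\Psi_j|\le Ce^{-\gamma j_0/4}\le1/2$.

By Brouwer's theorem $\Psi_{j_0}$ has a fixed point $a\in\mathbb B$. Suppose that $a\in D_j$ and $a_i=\Psi_i(a)$ for $j_0\le i\le j$; this is true for $j=j_0$. Then $\Theta_j(a)=1$, so that $a_{j+1}=\Lambda\Psi_j(a)+r_j=\Psi_{j+1}(a)$ and $a\in D_{j+1}$.

Hence $a$ lies in every $D_j$, and \eqref{eq:decay} holds for all $\tau\ge j_0$. It follows that $\zeta\to0$ and, by Lem.~\ref{lem:velocity}, that $\nabla V(\tau,0)\to\nabla\bar u(0)=-\Id$. In the chart we have $\nu(T-t)\nabla u(t,\zeta)=\nabla V(\tau,0)$. The Christoffel terms vanish in the limit, because $e^{-\nu\tau}u(t,\zeta)\to0$.
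\end{proof}

\section{Completeness of the smooth diffeomorphism group}

We now return to $s>d/2+1$ and work under the following hypothesis.
\begin{equation}\label{eq:H}\tag{H}
\parbox{0.8\textwidth}{The metric $G^s$ is smooth on $\mc D^s(M)$. If $M=\R^d$, then $A$ is translation invariant.}
\end{equation}
It holds for $A=(1+\Delta)^s$ by \cite{BEK15,BBCEK20}. Under \eqref{eq:H} the energy $\mc E(\ph)=\int_0^1G^s_\ph(\p_t\ph,\p_t\ph)\,dt$ is a smooth function on the path space $H^1([0,1],\mc D^s(M))$.

Fix a path $\ph$ in this space. We use a chart $w\mapsto\exp^g_{\ph^0}w$ around it, where $\ph^0$ is a smooth path close to $\ph$; on $\R^d$ we take $\ph^0=\Id$. After parallel transport in $t$, the model space is $\mc H=H^1([0,1],H^s)$. Let $w_0$ correspond to $\ph$, and let $Q_w$ be the second derivative of $\mc E$ at $w$ in this chart.

\begin{lemma}\label{lem:garding}
If $h_i\in\mc H$ are unit vectors with $h_i(0)=0$ that converge weakly to $0$, then $\liminf Q_{w_0}(h_i,h_i)>0$.
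\end{lemma}

\begin{proof}
The form $Q_w$ depends continuously on $w$. It therefore suffices to bound $\liminf Q_w(h_i,h_i)$ from below by a positive constant, uniformly for smooth, compactly supported $w$ near $w_0$.

Let $\gamma$ be the path given by $w+\ep h$. Put $u=\p_t\gamma\circ\gamma^{-1}$ and $Y=\p_\ep\gamma\circ\gamma^{-1}$, let $m$ be the momentum of $u$, and let a prime denote $\p_\ep$ at $\ep=0$. For smooth $h$ we have
\[
u'=\p_tY+[u,Y]\,,\qquad u''=\p_tY'+[u,Y']+[u',Y]\,,
\]
and $Y'+\nabla_YY$ is a pointwise quadratic expression in $Y$ with smooth coefficients. Integration by parts gives
\[
\tfrac12Q_w(h,h)=\int_0^1\!\!\int_M g(Au',u')+\Big[\int_M m\cdot Y'\Big]_0^1+\int_0^1\!\!\int_M\big(\mc L_Ym\cdot u'-(\p_tm+\mc L_um)\cdot Y'\big)\,.
\]
This formula extends to all $h\in\mc H$ by density.

For $h=h_i$, the fields $Y_i$ are bounded in $C([0,1],H^s)$ and tend to $0$ in $C([0,1],H^1_{\rm loc})$. The $u_i'$ are bounded in $L^2([0,1],H^s)$. Since $m$ is smooth and decays at infinity, all terms but the first tend to $0$.

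For the first term, write $Y\circ\gamma=\mathsf ah$, where $\mathsf a$ is the differential of $\exp^g$ at $w$. Then
\[
u'\circ\gamma=\nabla_t(\mathsf ah)-\nabla_{\mathsf ah}u=\mathsf a(\p_th+\mathsf bh)\,.
\]
Here $\mathsf b$ is smooth and compactly supported, and it is bounded in $L^2([0,1],L^\infty)$ uniformly in $w$. Multiplication by $\mathsf a^{-1}$ is bounded on $H^s$ uniformly in $w$. So is composition with $\gamma(t)$, since composition is uniformly bounded on metric balls \cite[Sect.~6]{BV17}. Thus $\|\p_th+\mathsf bh\|_{H^s}\le C\|u'\|_{H^s}$.

The commutator of $\mathsf b(t)$ with $(1+\Delta)^{s/2}$ is compact from $H^s$ to $L^2$. Hence, uniformly in $t$,
\[
\|\mathsf bh_i\|_{H^s}\le C\|\mathsf b\|_{L^\infty}\|h_i\|_{H^s}+o(1)\,.
\]
As $h_i(0)=0$, Gronwall's inequality yields $1=\|h_i\|_{\mc H}\le C\|u_i'\|_{L^2([0,1],H^s)}+o(1)$, with $C$ independent of $w$.
\end{proof}

\begin{theorem}\label{thm:smooth}
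Let $s>d/2+1$ and assume \eqref{eq:H}. Every geodesic $\ph:[0,1]\to\mc D^s(M)$ with endpoints in $\Diff(M)$ is a smooth curve in $\Diff(M)$.
\end{theorem}

\begin{proof}
For $X\in T\mc D^s(M)$ near $X_0=\p_t\ph(0)$, let $\gamma_X$ be the geodesic with initial velocity $X$. It depends smoothly on $X$. The derivative of $X\mapsto\gamma_X$ at $X_0$ is an isomorphism onto the closed subspace of Jacobi fields in $\mc H$. A Jacobi field $J$ satisfies $Q_{w_0}(J,h)=0$ whenever $h(0)=h(1)=0$.

Choose a sequence $f_l\in C_c^\infty([0,1]\times M\times M)$ such that the differentials at $\ph$ of the functionals
\[
\pi_l(\gamma)=\int_0^1\!\!\int_Mf_l(t,x,\gamma(t,x))\,d\mathrm{vol}(x)\,dt
\]
separate the points of $\mc H$. We claim that for some $N$ the derivative at $X_0$ of
\[
\Xi(X)=\big(\gamma_X(0),\gamma_X(1),\pi_1(\gamma_X),\dots,\pi_N(\gamma_X)\big)
\]
is bounded from below. If not, there are unit Jacobi fields $J_i$ with $J_i(0),J_i(1)\to0$ in $H^s$ and $D\pi_l(J_i)\to0$ for every $l$. Then $J_i\to0$ weakly. Subtracting the linear interpolation of the boundary values, we obtain $h_i$ that vanish at both ends and satisfy $h_i-J_i\to0$. Thus $Q_{w_0}(h_i,h_i)=Q_{w_0}(h_i-J_i,h_i)\to0$, which contradicts Lem.~\ref{lem:garding}. So $\Xi$ is an immersion at $X_0$ and has a smooth local left inverse.

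Let $M$ be closed and let $\psi_\ep$ be the flow of a smooth vector field $Z$. The curves $\ph_\ep=\ph\circ\psi_\ep$ are geodesics, and their initial velocities $X_\ep$ depend continuously on $\ep$. Their endpoints depend smoothly on $\ep$ by assumption. So do the numbers $\pi_l(\ph_\ep)$, as a change of variables in the integral shows. Therefore $\Xi(X_\ep)$ is smooth in $\ep$. Applying the left inverse, we see that $X_\ep$, and with it $(t,\ep)\mapsto\ph_\ep(t)\in\mc D^s(M)$, is smooth for small $\ep$.

Differentiating in $\ep$ shows that all derivatives $\p_t^iZ^j\ph$ are of class $H^s$, continuously in $t$. Since $Z$ was arbitrary, $\ph$ is smooth. On $\R^d$ the same argument applies to $\ph_\ep=\psi_\ep^{-1}\circ\ph\circ\psi_\ep$ with translations $\psi_\ep$.
\end{proof}

We can now collect our results for the usual family of Sobolev metrics.

\begin{corollary}
Let $M$ be $\R^d$ or a closed Riemannian manifold, let $s\ge0$ and let $A=(1+\Delta)^s$.
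\begin{enumerate}
\item $(\Diff(M),G^s)$ is geodesically complete if and only if $s\ge d/2+1$.
\item If $s>d/2+1$, then any two elements of $\Diff(M)_0$ are joined by a minimizing geodesic in $\Diff(M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement follows from Thms.~\ref{thm:global} and~\ref{thm:blowup} and Rem.~\ref{rem:zero}. For the second, \cite{BV17} provides a minimizing geodesic in $\mc D^s(M)_0$, and it is smooth by Thm.~\ref{thm:smooth}.
\end{proof}

The same arguments prove the theorem of the introduction for the more general operators stated there.

\begin{openquestion*}
Are any two elements of $\Diff(M)_0$ joined by a smooth minimizing geodesic when $s=d/2+1$? Does Thm.~\ref{thm:blowup} hold for inertia operators with an arbitrary principal symbol?
\end{openquestion*}

\end{document}
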